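\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Def}[Th]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The spaces of mean convex and $k$-convex hypersurfaces]{Homotopy type of the spaces of mean convex and $k$-convex hypersurfaces in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that the space of closed embedded $k$-convex hypersurfaces in $\R^{n+1}$ is weakly homotopy equivalent to the space of domains equipped with a function of index less than $k$. We also prove the conjecture of Buzano--Haslhofer--Hershkovits that the space of $2$-convex spheres is contractible in every dimension. For $n\geq5$, isotopic mean convex hypersurfaces are isotopic through mean convex ones, while the space of $3$-convex spheres is connected if and only if the stable Andrews--Curtis conjecture holds. As an application, we characterize when the singularities of mean convex mean curvature flow with at least $k$ flat directions can be removed by deforming the initial hypersurface.
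\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A hypersurface in $\R^{n+1}$ is called \emph{$k$-convex} if the sum of its $k$ smallest principal curvatures is positive. The case $k=n$ is mean convexity. Mean curvature flow preserves these conditions, and a basic geometric reason for studying its singularities is to learn which $k$-convex hypersurfaces can be deformed into one another.

For $k=2$ this program has been very successful. The singularities are modeled on spheres and necks, and there is a flow with surgery \cite{HS09,BH16,HK17b}. Using it, Buzano--Haslhofer--Hershkovits proved that the space of $2$-convex embedded spheres is connected \cite{BHH21}, and they found the components of the space of $2$-convex tori \cite{BHH19}. As a higher dimensional version of Smale's conjecture, they conjectured that the space of $2$-convex spheres is contractible.

For $k\geq3$, and already for mean convex hypersurfaces in $\R^4$, one meets singularities modeled on $S^{n-2}\times\R^2$, which are known as bubble sheets. An early step in their analysis was Zhu's theorem \cite{Zhu22} that the translators in $\R^4$ obtained by Hamilton's blow-up of embedded mean convex flows are $SO(2)$ symmetric. The possible singularity models have since been classified, in $\R^4$ by Choi--Haslhofer--Hershkovits \cite{CHH23} and Choi--Haslhofer \cite{CH24}, and in all dimensions by Bamler--Lai \cite{BL25}. There is now a mean convex flow with surgery \cite{Sze26}, and generic flows have finitely many singularities \cite{DHS26}.

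We study the deformation problem itself, for all $k$ and for families with any number of parameters. The deformations are constructed directly, without using the flow, and the result is then applied to the flow.

Let $\cC_k$ be the space of closed, connected, embedded $k$-convex hypersurfaces in $\R^{n+1}$, with the smooth topology. We identify a hypersurface with the compact domain $\Omega$ that it bounds. A \emph{defining function} of $\Omega$ is a smooth function $\vp$ which is negative in the interior and satisfies $\vp=0$, $d\vp\neq0$ on $\partial\Omega$. We say that $\vp$ has \emph{index less than $k$} if at each critical point its Hessian has fewer than $k$ nonpositive eigenvalues.

Let $\cF_k$ be the space of pairs $(\Omega,\vp)$, where $\Omega$ is any compact smooth domain with connected boundary and $\vp$ is a defining function of index less than $k$. No curvature condition is imposed, so $\cF_k$ is an object of differential topology. It can be thought of as the space of embedded handlebodies with handles of index at most $k-1$. Let $\cP_k\subset\cF_k$ consist of the pairs such that the level sets of $\vp$ are $k$-convex at all regular points, and the $k$ smallest eigenvalues of $\Hess\vp$ have positive sum at all critical points. Our main theorem is the following.

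\begin{Th}\label{main}
Let $2\leq k\leq n$. The projection $\cP_k\to\cC_k$ and the inclusion $\cP_k\to\cF_k$ are weak homotopy equivalences. In particular $\cC_k$ is weakly homotopy equivalent to $\cF_k$.
\end{Th}

What this space looks like depends strongly on $k$. Write $\cS_k\subset\cC_k$ for the hypersurfaces diffeomorphic to $S^n$. For $k=2$, a separate argument proves the conjecture of \cite{BHH21}.

\begin{Th}\label{two convex}
For every $n\geq2$, the space $\cS_2$ of $2$-convex embedded spheres in $\R^{n+1}$ is contractible.
\end{Th}

At the other end of the range, Theorem \ref{main} combines with results of high dimensional topology.

\begin{Th}\label{mean convex}
Let $n\geq5$.
\begin{enumerate}
\item Two hypersurfaces in $\cC_n$ are isotopic through mean convex hypersurfaces if and only if they are isotopic.
\item $\cS_k$ is connected for $4\leq k\leq n$.
\item For each $j\geq1$ we have $\pi_{4j}(\cS_n)\neq0$ when $n$ is large. Thus the space of mean convex spheres is not contractible in high dimensions.
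\end{enumerate}
\end{Th}

The case $k=3$ is governed by combinatorial group theory. Two finite group presentations are \emph{stably Andrews--Curtis equivalent} if they are related by the following operations: inverting a relator, conjugating it, or multiplying it by another relator; applying an automorphism of the free group to all relators; adding a new generator $x$ together with the relator $x$, or the reverse. A presentation is \emph{balanced} if it has as many relators as generators. The stable Andrews--Curtis conjecture \cite{AC65,HAM93} asserts that every balanced presentation of the trivial group is equivalent to the empty presentation.

\begin{Th}\label{three convex}
For $n\geq3$, every $M=\partial\Omega\in\cC_3$ determines a stable Andrews--Curtis class of presentations of $\pi_1(\Omega)$, which is invariant under $3$-convex isotopy.
\begin{enumerate}
\item If $n\geq5$, this gives a bijection from $\pi_0(\cC_3)$ to the set of classes of all finite presentations. Moreover, $\cS_3$ is connected if and only if the stable Andrews--Curtis conjecture is true.
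\item If $n=3$, then for every $m\geq2$ there is a mean convex sphere in $\R^4$, isotopic to the round sphere, whose class is that of $\langle x,y\mid xyx=yxy,\ x^{m+1}=y^{m}\rangle$.
\end{enumerate}
\end{Th}

We now return to the flow. All singularities of the level set flow of a mean convex hypersurface are modeled on cylinders $S^{n-j}\times\R^j$ \cite{Whi03,Whi15,HK17a}. White \cite{Whi13} showed that topology can force singularities with large $j$. The next theorem says exactly when they can be avoided.

\begin{Th}\label{flow}
Let $M=\partial\Omega\in\cC_n$ and $2\leq k\leq n$. The following are equivalent:
\begin{enumerate}
\item[(a)] $M$ can be joined in $\cC_n$ to a hypersurface whose flow only has singularities modeled on $S^{n-j}\times\R^j$ with $j<k$;
\item[(b)] $M$ can be joined in $\cC_n$ to a $k$-convex hypersurface.
\end{enumerate}
If $n\geq5$, they hold if and only if $\Omega$ has a handle decomposition with all indices less than $k$. If $M$ is a sphere in $\R^4$, then bubble sheets can be removed by a mean convex isotopy if and only if $M$ can be joined in $\cC_3$ to the round sphere.
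\end{Th}

The closest earlier results to Theorem \ref{main}, besides \cite{BHH21,BHH19}, concern a single hypersurface. Sha \cite{Sha86} and Wu \cite{Wu87} proved that a $k$-convex domain is built from handles of index less than $k$; see also Harvey--Lawson \cite{HL13}. Conversely, Lawson--Michelsohn \cite{LM84} and Sha \cite{Sha87} showed that attaching such handles preserves mean convexity and $k$-convexity. In particular, for $n\geq5$ a hypersurface $\partial\Omega$ is isotopic to a mean convex one exactly when $\pi_1(\partial\Omega)\to\pi_1(\Omega)$ is onto \cite{LM84}. Theorem \ref{mean convex}(1) is the corresponding uniqueness statement. Our bending construction follows the idea of these papers and of Gromov--Lawson \cite{GL80}. Parametrized versions for positive scalar curvature are due to Chernysh \cite{Che04} and Walsh \cite{Wal14}. Theorem \ref{main} is also analogous to the comparison of Stein and Weinstein structures by Cieliebak--Eliashberg \cite{CE12}.

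The plan of the paper is as follows. Section \ref{sec:prelim} collects the definitions and some soft lemmas. Section \ref{sec:improvement} contains the main construction, Theorem \ref{improvement}. It keeps one function fixed and makes its level sets $k$-convex for a whole compact set of metrics. We pass one critical level at a time:
\begin{enumerate}
\item We stretch the region where $k$-convexity is already known until it almost reaches the critical level.
\item Near a critical point the function is $f(x)+|y|^2$, where $x$ has fewer than $k$ components. Squeezing the $y$ directions produces $k$-convexity in a thin tube around $\{y=0\}$. The critical point of $f$ may be arbitrarily degenerate, as long as it is isolated.
\item We lower the critical value inside this tube, so that the new critical sublevel set lies where $k$-convexity is known.
\end{enumerate}
None of these steps destroys $k$-convexity for the metrics which had it from the start. This allows us to pass to families of functions in Section \ref{sec:proofs} by Weiss's microfibration lemma, with no analysis of bifurcations. The remaining theorems are proved there too. For Theorem \ref{two convex} we use the theorem of Alexander--Berg--Bishop \cite{ABB93}, which implies that a $2$-convex ball is a CAT(0) space.

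Finally, we do not decide whether the space of mean convex spheres in $\R^4$ is connected. By Theorem \ref{three convex}(2), a positive answer would stably trivialize all the presentations listed there, which are the standard candidates for a counterexample to the Andrews--Curtis conjecture.

\section{Preliminary}\label{sec:prelim}

Throughout the paper $N=n+1$ and $2\leq k\leq n$. Spaces of functions, metrics and embeddings carry the smooth topology. Let $\cD$ be the space of compact smooth domains in $\R^N$ with connected boundary. For $W\in\cD$, the map $\iota\mapsto\iota(W)$ makes $\Emb(W,\R^N)$ a principal bundle over a union of components of $\cD$. The pairs $(\Omega,\vp)$ form an associated bundle. So a family of pairs parametrized by a disk has the form $(\iota_b(W),\vp_b\circ\iota_b^{-1})$, where $\iota_b$ and $\vp_b\in C^\infty(W)$ depend continuously on $b$.

For a symmetric bilinear form $B$ and a $k$-plane $P$, we write $\tr_PB$ for the trace of $B|_P$. We call $B$ \emph{$k$-positive} if all these traces are positive.

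\begin{Def}
A function $\vp$ is \emph{$k$-convex at $z$ for the metric $g$} if $\tr_P\Hess_g\vp>0$ for every $k$-plane $P\subset\ker d\vp_z$. If $K$ is a set of pairs $(z,g)$, we say that $\vp$ is $k$-convex on $K$ if this holds for every pair in $K$.
\end{Def}

Thus $\cP_k$ consists of the domains with a $k$-convex defining function. The condition is unchanged if $\vp$ is replaced by $\alpha\circ\vp$ with $\alpha'>0$. If $\vp$ is $k$-convex on a compact set $K$, then by compactness of the Grassmannian there is $c_0>0$ such that
\begin{align}\label{open}
(z,g)\in K,\quad \big|d\vp_z|_P\big|\leq c_0\quad\Longrightarrow\quad \tr_P\Hess_g\vp\geq c_0 .
\end{align}
In particular, $k$-convexity on $K$ survives $C^2$ small perturbations.

Fix a smooth even function $\mu$ with $\mu(t)=|t|/2$ for $|t|\geq1$ and $\mu''>0$ on $(-1,1)$. The regularized maximum is
\[
M_\ve(a,b)=\frac{a+b}{2}+\ve\mu\Big(\frac{a-b}{\ve}\Big).
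\]
It lies between $\max(a,b)$ and $\max(a,b)+\ve$, and it equals $\max(a,b)$ if $|a-b|\geq\ve$.

\begin{Lemma}\label{max}
Consider a compact set of quadruples $(z,g,\vp_1,\vp_2)$. Suppose that for each of them, $\vp_i$ is $k$-convex at $z$ for $g$ whenever $\vp_i(z)=\max(\vp_1(z),\vp_2(z))$. Then for all sufficiently small $\ve$ and all these quadruples, $M_\ve(\vp_1,\vp_2)$ is $k$-convex at $z$ for $g$.
\end{Lemma}

\begin{proof}
Put $t=(\vp_1-\vp_2)/\ve$ and $\lambda=\frac12+\mu'(t)\in[0,1]$. The function $F=M_\ve(\vp_1,\vp_2)$ satisfies
\begin{align}
dF&=\lambda\, d\vp_1+(1-\lambda)\,d\vp_2,\label{dmax}\\
\Hess F&=\lambda\Hess\vp_1+(1-\lambda)\Hess\vp_2+\ve^{-1}\mu''(t)(d\vp_1-d\vp_2)^2.\notag
\end{align}
Suppose that along a sequence $\ve\to0$ there are quadruples and $k$-planes $P\subset\ker dF$ with $\tr_P\Hess F\leq0$. We may assume that the quadruples, $P$ and $\lambda$ converge. In the limit
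\begin{align}\label{limit trace}
\lambda\tr_P\Hess\vp_1+(1-\lambda)\tr_P\Hess\vp_2\leq0,
\end{align}
and each $\vp_i$ with a nonzero weight attains the maximum at $z$. If $\lambda\in\{0,1\}$, then by \eqref{dmax} the differential of the function with weight one vanishes on $P$. If $0<\lambda<1$, then $\mu''(t)$ is bounded below along the sequence. Hence $d\vp_1=d\vp_2$ on the limit plane, and both vanish there by \eqref{dmax}. In either case \eqref{limit trace} contradicts the assumption.
\end{proof}

The next statement is a special case of \cite[Lemma 2.2]{Wei05}, because the restriction of a Serre fibration to an open set is a Serre microfibration. Weakly contractible spaces are nonempty by convention.

\begin{Lemma}[Weiss]\label{weiss}
Let $\pi:E'\to B$ be a Serre fibration and let $E\subset E'$ be open. If $E\cap\pi^{-1}(b)$ is weakly contractible for every $b\in B$, then $\pi|_E$ is a Serre fibration, and hence a weak homotopy equivalence.
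\end{Lemma}

We can now prove the easy half of Theorem \ref{main}. The existence of a $k$-convex defining function is well known (cf.\ \cite{HL13}).

\begin{Lemma}\label{projection}
The projection $\cP_k\to\cC_k$ is a weak homotopy equivalence.
\end{Lemma}

\begin{proof}
By Lemma \ref{weiss} it is enough to show that the fiber over each $\Omega\in\cC_k$ is weakly contractible. Any defining function $\rho$ is $k$-convex on $\{\rho\geq-2a\}$ for some $a>0$. Choose $\delta>0$ with $\delta|z|^2\leq a$ on $\Omega$. By Lemma \ref{max}, $M_\ve(\rho,\delta|z|^2-2a)$ is a $k$-convex defining function for small $\ve$. So the fiber is nonempty.

A compact family in the fiber can be deformed by $\vp\mapsto(e^{\Lambda\vp}-1)/\Lambda$, starting from the identity at $\Lambda=0$. The new Hessian is $e^{\Lambda\vp}(\Hess\vp+\Lambda\, d\vp^2)$, which is $k$-positive everywhere for large $\Lambda$ by \eqref{open}. The defining functions with $k$-positive Hessian form a convex subset of the fiber, so the family is null-homotopic.
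\end{proof}

In the applications we use the standard dictionary between Morse functions and handles \cite{Mil65,Cer70}. Isotopies of attaching maps, handle slides, and the creation or cancellation of a pair of handles are realized by paths of functions with only nondegenerate and birth-death critical points. Conversely, a generic path changes the handle decomposition by these moves. At the birth of a pair with indices $j-1$ and $j$, the Hessian has $j$ nonpositive eigenvalues. So generic paths in $\cF_k$ correspond to ambient isotopies together with handle moves involving only indices less than $k$.

\section{Convexity Improvement}\label{sec:improvement}

In this section we deform a fixed function by isotopies. We first need a way of lowering a function by a definite amount inside an arbitrarily thin tube. The profile is given by the next lemma, which is proved in Appendix \ref{app:profile}.

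\begin{Lemma}\label{profile}
For any $\delta,D>0$ there is a smooth nondecreasing function $G$ on $[0,\infty)$ which is constant near $0$, satisfies $G(0)\leq-D$, vanishes on $[\delta,\infty)$, and is such that
\begin{align}\label{profile ineq}
\sigma'\geq-\delta\Big(1+\frac{\sigma}{r}\Big),\qquad\text{where }\ \sigma=\frac{G'}{\sqrt{1+G'^2}}.
\end{align}
\end{Lemma}

\begin{Lemma}\label{bending}
Let $q\leq k-1$, and let $\vp=f(x)+r^2$ be defined on an open subset of $\R^q\times\R^{N-q}$ with coordinates $(x,y)$, where $r=|y|$. Suppose that $\vp$ is $k$-convex on a compact set $K$ of pairs $(z,g)$. If $\delta$ is small enough, then for every $D$ and every $G$ as in Lemma \ref{profile}, the function $\psi=\vp+G(r)$ is $k$-convex on $K$.
\end{Lemma}

\begin{proof}
The constants below depend only on $K$ and $\vp$. It suffices to consider points with $0<r\leq\delta$. Let $P$ be a $k$-plane in the kernel of
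\[
d\psi=df+(2r+G')\,dr .
\]
We have $\Hess_gr=r^{-1}\Pi+O(1)$, where $\Pi=|dy|^2-dr^2\geq0$.

We claim that $\tr_P\Pi\geq c_1>0$. Let $V$ be the span of $\partial_r$ and the $x$ directions, and let $V^\perp$ be its Euclidean orthogonal complement. The form $d\psi$ vanishes on $V^\perp$ but not on $\partial_r$. Hence $\ker d\psi=V^\perp\oplus V_0$, where $V_0\subset V$ has dimension $q<k$. It follows that $P$ contains a nonzero vector $v\in V^\perp$, and $\Pi(v,v)$ is the square of its Euclidean length. The metrics in $K$ are uniformly equivalent to the Euclidean one, so the claim follows.

Put $w=\sqrt{1+G'^2}$, so that $G'=\sigma w$ and $G''=\sigma'w^3$. On $P$ we have $|dr|\leq C$ and $G'|dr|\leq|df|\leq C$, and therefore $|dr|\leq C/w$. We insert this and \eqref{profile ineq} into
\[
\Hess_g\psi=\Hess_g\vp+G'\Hess_gr+G''dr^2 .
\]
Since $\sigma\leq\delta\sigma/r$, for small $\delta$ we get
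\begin{align*}
\frac1w\tr_P\Hess_g\psi&\geq\frac1w\tr_P\Hess_g\vp+c_1\frac{\sigma}{r}-C\sigma-C\delta\Big(1+\frac\sigma r\Big)\\
&\geq\frac1w\tr_P\Hess_g\vp+\frac{c_1}{2}\frac{\sigma}{r}-C\delta .
\end{align*}
There is a constant $\Lambda$ such that the right hand side is positive when $\sigma/r\geq\Lambda$. Otherwise $\sigma\leq\Lambda\delta$. For small $\delta$ we then have $w\leq2$, and $|d\vp|=G'|dr|\leq C\Lambda\delta\leq c_0$ on $P$. By \eqref{open}, the right hand side is at least $c_0/2-C\delta>0$.
\end{proof}

\begin{Th}\label{improvement}
Let $W$ be a compact connected $N$-manifold with nonempty boundary, and let $\vp$ be a defining function of index less than $k$ with finitely many critical points. Let $\cG_0\subset\cG$ be compact sets of metrics on $W$, and suppose that $\vp$ is $k$-convex on $W\times\cG_0$. Then there is a path of embeddings $h_t:W\to W$, $0\leq t\leq1$, with $h_0=\mathrm{id}$, such that
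\begin{enumerate}
\item $\vp$ is $k$-convex on $W$ for $h_t^*g$, for all $g\in\cG_0$ and all $t$;
\item $\vp$ is $k$-convex on $W$ for $h_1^*g$, for all $g\in\cG$.
\end{enumerate}
\end{Th}

\begin{proof}
A path of embeddings that starts at the identity and satisfies (1) will be called a \emph{move}. After each move we replace $\cG_0,\cG$ by $h_1^*\cG_0,h_1^*\cG$, and we keep $\vp$ unchanged. Moves can be concatenated in this way. Note that $\vp$ is $k$-convex at $z$ for $h^*g$ if and only if $\vp\circ h^{-1}$ is $k$-convex at $h(z)$ for $g$.

Write $W^a=\{\vp\leq a\}$. We show by induction on the critical values $c$ that, after finitely many moves, $\vp$ is $k$-convex on $W^c\times\cG$. Fix $c$, and assume that this has been achieved for the preceding critical value $c^-$, if there is one.

\medskip
\noindent\textbf{Step 1:} We fix coordinates and cutoff functions, which depend only on $\vp$.

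By the Morse lemma with parameters, each critical point at level $c$ is the origin of a chart $U=\{|x|<8R,\ |y|<8R\}$ in which
\[
\vp=f(x)+r^2,\qquad x\in\R^q,\quad q\leq k-1,\quad r=|y| .
\]
We choose these charts disjoint, away from $\partial W$, and free of other critical points. All constructions below are made simultaneously in all of them, with the same constants.

Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[3/2,\infty)$. Put
\[
\chi=\zeta\Big(\frac{|x|}{R}\Big)\zeta\Big(\frac rR\Big),\qquad
\tilde\chi=\zeta\Big(\frac{|x|}{2R}\Big)\zeta\Big(\frac r{2R}\Big),\qquad
Q=\{|x|\leq4R,\ r\leq4R\}.
\]
Then $\tilde\chi=1$ near $\supp\chi$, and $\supp\tilde\chi$ lies in the interior of $Q$. Since $d\vp\neq0$ on $\supp d\chi$, we can fix $\eta>0$ such that $\vp-s\chi$ has the same critical points as $\vp$ for all $s\in[0,2\eta]$. We also require that $[c-3\eta,c)$ contains no critical value of $\vp$.

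\medskip
\noindent\textbf{Step 2:} After a move, $\vp$ is $k$-convex on $W^{c-\eta}\times\cG$.

If $c$ is the lowest critical value, this set is empty. Otherwise, by openness $\vp$ is $k$-convex on $W^a\times\cG$ for some $a\in(c^-,c-\eta)$. Multiply $-\nabla\vp/|\nabla\vp|^2$, formed with any fixed metric, by a function of $\vp$ which is compactly supported in $(c^-,c)$. For a suitable choice, the flow $h_t$ of this vector field satisfies $h_1(W^{c-\eta})\subset W^a$. Each $\vp\circ h_t^{-1}$ has the form $\alpha_t\circ\vp$ with $\alpha_t'>0$. So $h_t$ is a move, and it has the required effect.

\medskip
\noindent\textbf{Step 3:} After another move, there is a tube $T=\{|x|\leq4R,\ r\leq\delta_0\}$, with $0<\delta_0<R$, such that $\vp-s\chi$ is $k$-convex on $T\times\cG$ for all $s\in[0,2\eta]$. The conclusion of Step 2 remains true.

Since $q<k$, every $k$-plane $P$ contains a nonzero vector with vanishing $x$ component. Thus $\tr_P|dy|^2$ has a positive lower bound on $Q\times\cG$. We can therefore fix $A$ so large that the Hessian of $\vp-s\chi+Ar^2$ is $k$-positive along $Q\cap\{r=0\}$, for all $g\in\cG$ and $s\in[0,2\eta]$.

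We introduce the term $Ar^2$ with a logarithmic cutoff (cf.\ \cite{BaH22}). For large $L$ let $\beta(r)=1-\zeta(L^{-1}\log(1/r))$. Then $\beta=1$ near $0$, $\beta=0$ for $r\geq e^{-L}$, and $|r\beta'|+|r^2\beta''|\leq C/L$. Put
\[
\vp_t=\vp+tbr^2,\qquad b=A\,\zeta\Big(\frac{|x|}{5R}\Big)\beta(r),\qquad 0\leq t\leq1 .
\]
Uniformly in $g\in\cG$ and $t$ we have
\[
d\vp_t=d\vp+O(A/L),\qquad \Hess_g\vp_t=\Hess_g\vp+2tb\,|dy|^2+O(A/L).
\]
Since $b\geq0$, \eqref{open} shows that for large $L$ the function $\vp_t$ is $k$-convex on $W\times\cG_0$ and on $W^{c-\eta}\times\cG$.

For large $L$ the function $r\sqrt{1+tb}$ has positive derivative in $r$. So $(x,y)\mapsto(x,\sqrt{1+tb}\,y)$ is a diffeomorphism of $W$ supported in $U$. Its inverse $h_t$ satisfies $\vp\circ h_t^{-1}=\vp_t$, and hence is a move. It preserves the conclusion of Step 2, because $\{\vp_1\leq c-\eta\}\subset W^{c-\eta}$. Near $Q\cap\{r=0\}$ we have
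\[
(\vp-s\chi)\circ h_1^{-1}=\vp-s\chi+Ar^2 .
\]
The choice of $A$ and compactness now give $\delta_0$.

\medskip
At this point $\vp$ is $k$-convex on the compact set
\[
K=(W\times\cG_0)\cup\big((W^{c-\eta}\cup T)\times\cG\big).
\]

\noindent\textbf{Step 4:} We lower the critical value through functions which are $k$-convex on $K$.

Choose $\ve\in(0,\eta)$ so small that for all $s'\in[0,\ve]$ and $s\in[0,2\eta]$:
\begin{enumerate}
\item[(i)] $\vp-s'\tilde\chi$ is $k$-convex on $K$;
\item[(ii)] $\vp-s'\tilde\chi-s\chi$ is $k$-convex on $T\times\cG$, and has the same critical points in $W$ as $\vp$.
\end{enumerate}
Next apply Lemma \ref{bending} to the part of $K$ lying over $Q$. It gives a profile $G$, with $\delta\leq\delta_0$ and $D=2\eta+2\ve$, such that
\[
\psi_1=\vp+G(r)-\frac\ve2
\]
is $k$-convex on that part of $K$. As $\tau$ goes from $0$ to $1$, let $(s',s)$ move smoothly along the segment from $(0,0)$ to $(\ve,0)$, and then along the segment from $(\ve,0)$ to $(\ve,2\eta)$. For $0<\ve'<\ve/4$ define on $Q$
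\[
\psi_2=\vp-s'\tilde\chi-s\chi,\qquad \psi^\tau=M_{\ve'}(\psi_1,\psi_2).
\]
Since $\psi_1\leq\vp-\ve/2$, we have $\psi^\tau=\vp$ wherever $\psi_2=\vp$. So $\psi^\tau$ extends smoothly to $W$ by $\vp$, and $\psi^0=\vp$.

Consider a point of $Q\setminus T$ where $\psi_2\geq\psi_1-\ve/4$. There $G=0$, so $s'\tilde\chi+s\chi\leq3\ve/4$. If $s>0$, then $s'=\ve$, hence $\tilde\chi<1$ and the point is not in $\supp\chi$. We conclude that
\begin{align}\label{active}
\psi_2=\vp-s'\tilde\chi\quad\text{near every point of $Q\setminus T$ where }\psi_2\geq\psi_1-\ve/4 .
\end{align}
By (i), (ii) and \eqref{active}, $\psi_2$ is $k$-convex at every pair of $K$ over $Q$ at which $\psi_2\geq\psi_1$. By Lemma \ref{max} we can fix $\ve'$ such that $\psi^\tau$ is $k$-convex on $K$ for all $\tau$.

\medskip
\noindent\textbf{Step 5:} The family $\psi^\tau$ comes from a move.

We first check that $\psi^\tau$ has the same critical points as $\vp$. There are three regions in $Q$.
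\begin{itemize}
\item Near $r=0$ we have $\psi^\tau=\psi_2$ by the choice of $D$, and (ii) applies.
\item For $0<r\leq\delta_0$, both $\partial_r\psi_1$ and $\partial_r\psi_2$ are positive. Hence $\partial_r\psi^\tau>0$ by \eqref{dmax}.
\item At a point with $r>\delta_0$, \eqref{dmax} and \eqref{active} give $d\psi^\tau=d\vp-s''d\tilde\chi$ for some $s''\in[0,\ve]$. This is nonzero by (ii).
\end{itemize}

Near the critical points of level $c$ we have $\psi^\tau=\vp-s-s'$. Take a vector field on $\R$ which equals $1$ near $[c-3\eta,c]$, and whose compact support contains neither $0$ nor any critical value of $\vp$ other than $c$. Let $\alpha_\tau$ be its flow at time $s+s'$. Then $\vp^\tau=\alpha_\tau\circ\psi^\tau$ agrees with $\vp$ near $\partial W$ and near all critical points. Therefore
\[
X_\tau=-\frac{\partial\vp^\tau}{\partial\tau}\,\frac{\nabla\vp^\tau}{|\nabla\vp^\tau|^2}
\]
is a smooth vector field which vanishes near $\partial W$. Its flow $h_\tau$ satisfies $\vp\circ h_\tau^{-1}=\vp^\tau$. Since $K$ contains $W\times\cG_0$, this is a move.

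\medskip
\noindent\textbf{Step 6:} Conclusion.

Outside $T$ we have $\psi^1\geq\vp-\ve/2$. Hence
\[
h_1(W^c)=\{\psi^1\leq c-2\eta-\ve\}\subset W^{c-\eta}\cup T .
\]
By Step 4, $\vp^1$ is $k$-convex on this set for every $g\in\cG$. So after the move of Step 5, $\vp$ is $k$-convex on $W^c\times\cG$. This completes the induction.

Once the last critical value $c$ has been treated, $\vp$ is $k$-convex on $W^a\times\cG$ for some $a\in(c,0)$. We push $W$ into $W^a$ along gradient lines, sending level sets to level sets as in Step 2. This final move gives (2).
\end{proof}

\section{The proof of the main theorem and its applications}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{projection} it remains to show that, for each $m\geq0$, every map of pairs $(D^m,\partial D^m)\to(\cF_k,\cP_k)$ can be deformed as a map of pairs into $\cP_k$. Write the map as $b\mapsto(\iota_b(W),\vp_b\circ\iota_b^{-1})$. By Appendix \ref{app:finite} we may assume that each $\vp_b$ has finitely many critical points.

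Let $\Emb=\Emb(W,\R^N)$. Let $\Emb_b$ be the open set of those $e\in\Emb$ for which $\vp_b\circ e^{-1}$ is $k$-convex in the Euclidean metric $g_{\mathrm{euc}}$. We claim that for each fixed $b$ the inclusion $\Emb_b\subset\Emb$ is a weak homotopy equivalence. Indeed, let $a\mapsto e_a$ be a map $(D^j,\partial D^j)\to(\Emb,\Emb_b)$, where $j\geq0$. Apply Theorem \ref{improvement} to $\vp_b$ with
\[
\cG=\{e_a^*g_{\mathrm{euc}}:a\in D^j\},\qquad\cG_0=\{e_a^*g_{\mathrm{euc}}:a\in\partial D^j\}.
\]
Then $e_a\circ h_t$ is a homotopy of pairs that ends in $\Emb_b$. This proves the claim.

Now let $E'$ be the space of pairs $(b,\gamma)$, where $b\in D^m$ and $\gamma:[0,1]\to\Emb$ is a path with $\gamma(0)=\iota_b$. The projection $E'\to D^m$ is a fibration. The subset $E$ defined by $\gamma(1)\in\Emb_b$ is open. Its fiber over $b$ is a homotopy fiber of $\Emb_b\subset\Emb$, so it is weakly contractible. By Lemma \ref{weiss}, $E\to D^m$ is a Serre fibration with weakly contractible fibers. Hence the section over $\partial D^m$ given by constant paths extends to a section $b\mapsto\gamma_b$ over $D^m$. The pairs
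\[
\big(\gamma_b(t)(W),\ \vp_b\circ\gamma_b(t)^{-1}\big),\qquad 0\leq t\leq1,
\]
form the required deformation.
\end{proof}

For Theorem \ref{two convex} we need a function on a $2$-convex ball whose sublevel sets never pinch. We do not require it to be constant on the boundary.

\begin{Lemma}\label{cat0}
If $\Omega\in\cC_2$ is simply connected, there is $\psi\in C^\infty(\Omega)$ with $\Hess\psi>0$ on $\Omega$ and $\partial_\nu\psi>0$ on $\partial\Omega$, where $\nu$ is the outward normal.
\end{Lemma}

\begin{proof}
Let $d$ be the length metric of $\Omega$. By \cite{ABB93}, a smooth Euclidean domain whose boundary has at most one negative principal curvature at each point is locally CAT(0) in its length metric. Since $\Omega$ is simply connected, it is CAT(0) by the Cartan--Hadamard theorem \cite[II.4.1]{BrH99}.

Fix an interior point $z_0$ and consider the Lipschitz function $u=d(z_0,\cdot)^2$. The CAT(0) inequality says that $u(\gamma(t))-t^2$ is convex along unit speed geodesics. Straight segments in $\Omega$ are geodesics. Hence $\Hess u\geq2$ in the interior, in the sense of distributions.

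Let $\rho$ be a defining function which equals the signed distance near $\partial\Omega$. Shortest paths in $\Omega$ are $C^{1,1}$, with curvature bounded in terms of the principal curvatures of $\partial\Omega$ \cite{ABB87}. Let $z$ be an interior point near $\partial\Omega$, and let $\gamma:[0,\ell]\to\Omega$ be the unit speed shortest path from $z_0$ to $z$. Then
\[
0\geq\rho(\gamma(\ell-t))\geq\rho(z)-t\langle\nabla\rho(z),\gamma'(\ell)\rangle-Ct^2 .
\]
If $u$ is differentiable at $z$, then $\nabla u(z)=2\ell\gamma'(\ell)$. Taking $t=|\rho(z)|^{1/2}$, we find
\[
\langle\nabla u,\nabla\rho\rangle\geq-C|\rho|^{1/2}\quad\text{almost everywhere near }\partial\Omega .
\]

Fix $\ve>0$ with $\ve|\Hess\rho|\leq1$ and put $v=u+\ve\rho$. Then $\Hess v\geq1$. For small $s$ we also have $\langle\nabla v,\nabla\rho\rangle\geq\ve/2$ almost everywhere on $\{\rho>-2s\}$. Mollifying at a scale much smaller than $s$ gives a smooth function $v_s$ on $\{\rho\leq-s\}$ with
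\[
\Hess v_s\geq1,\qquad|\nabla v_s|\leq C,\qquad\langle\nabla v_s,\nabla\rho\rangle>0\ \text{ on }\{\rho=-s\},
\]
where $C$ is independent of $s$.

Let $\Phi_s$ be the flow of a fixed vector field equal to $-\nabla\rho$ near $\partial\Omega$. It maps $\Omega$ onto $\{\rho\leq-s\}$ and sends $\nu$ to $\nabla\rho$. So $\psi=v_s\circ\Phi_s$ has $\partial_\nu\psi>0$. Moreover
\[
\Hess\psi\geq D\Phi_s^{T}D\Phi_s-C|D^2\Phi_s|,
\]
which is positive definite for small $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two convex}]
The space $\cS_2$ is a metrizable Fr\'echet manifold. By \cite{Pal66} it suffices to contract every continuous family $\Omega_b\in\cS_2$, $b\in S^m$, $m\geq0$.

\medskip
\noindent\textbf{Step 1:} We choose functions as in Lemma \ref{cat0} continuously in $b$.

By van Kampen's theorem each $\Omega_b$ is simply connected, so the lemma applies. The function obtained for one $b$, extended smoothly to $\R^N$, also works for nearby $b$. Both conditions in the lemma are preserved by convex combinations. A partition of unity on $S^m$ therefore gives a continuous family $\psi_b$.

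All critical points of $\psi_b$ in $\Omega_b$ are nondegenerate interior minima, and the flow of $-\nabla\psi_b$ maps $\Omega_b$ into itself. The basins of attraction are disjoint open sets covering the connected set $\Omega_b$. Hence there is exactly one critical point. We normalize $\psi_b$ to vanish there. For some $s_0>0$ and all $b$, the set $\Omega_b\cap\{\psi_b\leq s_0\}$ lies in a Euclidean ball in the interior of $\Omega_b$, so it is a uniformly convex body.

\medskip
\noindent\textbf{Step 2:} We cut $\Omega_b$ by the sublevel sets of $\psi_b$.

Choose a continuous family of defining functions $\rho_b$, extended to be positive outside $\Omega_b$. There is $a>0$ such that on $\{-a\leq\rho_b\leq0\}$ the function $\rho_b$ is $2$-convex and $\langle\nabla\rho_b,\nabla\psi_b\rangle>0$. Let $s_1=1+\max_b\max_{\Omega_b}\psi_b$. For $s\in[s_0,s_1]$ and small $\ve$ put
\[
F=M_\ve(\rho_b,\psi_b-s),\qquad\Omega_{b,s}=\{F\leq0\}\subset\Omega_b .
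\]
At a zero of $F$, each of the functions $\rho_b$ and $\psi_b-s$ that has nonzero weight in \eqref{dmax} is at least $-2\ve$. If $2\ve<\min(a,s_0)$, it follows that $dF(\nabla\psi_b)>0$ there. So $\Omega_{b,s}$ is a continuous family of smooth domains. Apply Lemma \ref{max} to the points of $\Omega_b$ where $\max(\rho_b,\psi_b-s)\geq-a$. It shows that all the $\Omega_{b,s}$ are $2$-convex when $\ve$ is small.

For small $\ve$ we also have $\Omega_{b,s_1}=\Omega_b$ and $\Omega_{b,s_0}=\Omega_b\cap\{\psi_b\leq s_0\}$. Thus the family has been deformed within $\cS_2$ to a family of uniformly convex bodies. Linear interpolation of support functions contracts this family to the unit ball.
\end{proof}

The proof of Theorem \ref{mean convex}(1) uses the following case of the two-index theorem of Hatcher and Igusa \cite[Chapter VI, Theorem 1.1]{Igu88}. See Frenck \cite{Fre22} for a similar use in positive scalar curvature.

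\begin{Th}[Hatcher--Igusa]\label{two index}
Let $(X;V_0,V_1)$ be a compact connected cobordism of dimension at least $6$ such that $(X,V_0)$ is $1$-connected. Any two Morse functions on it without critical points of index $0$ or $1$ are joined by a path of functions whose critical points are either nondegenerate of index at least $2$, or birth-death points between two such indices.
\end{Th}

\begin{proof}[Proof of Theorem \ref{mean convex}]
(1) Let $\Omega_0,\Omega_1\in\cC_n$ be isotopic, and choose Morse functions $\vp_i$ with $(\Omega_i,\vp_i)\in\cP_n$. By Theorem \ref{main} it suffices to join these pairs in $\cF_n$. Transporting $\vp_1$ by an ambient isotopy, we may assume that both functions are defined on $\Omega_0$. We lower one minimum of each function until it is the unique absolute minimum. After an isotopy of $\Omega_0$ and a reparametrization of the values, the two functions agree near a small ball $B$ which is a sublevel set of both.

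The functions $-\vp_i$ on the cobordism $X=\Omega_0\setminus\operatorname{int}B$ from $\partial\Omega_0$ to $\partial B$ have all indices at least $N-(n-1)=2$. In particular $(X,\partial\Omega_0)$ is $1$-connected. Theorem \ref{two index} now gives a path in $\cF_n$.

\medskip
(2) Let $\Omega\in\cS_k$ and let $\vp$ be a $k$-convex Morse defining function. By Alexander duality and van Kampen's theorem, $\Omega$ is contractible. So the complement of a small ball is a simply connected h-cobordism of dimension $N\geq6$. We follow the proof of the h-cobordism theorem. First the extra $0$-handles are cancelled and the $1$-handles are traded for $3$-handles \cite[Theorem 8.1]{Mil65}. All indices in the cobordism then lie between $2$ and $k-1\leq N-2$. The remaining handles are cancelled by slides and isotopies, without creating new ones \cite[Theorem 7.8]{Mil65}.

Since $k\geq4$, this is a path in $\cF_k$. It ends at a function $\vp'$ whose only critical point is a nondegenerate minimum. We continue it by $(\{\vp'\leq c\},\vp'-c)$, letting $c$ decrease until the domain and the function are uniformly convex. By Theorem \ref{main}, $\Omega$ is joined in $\cC_k$ to a uniformly convex body, and hence to the unit ball.

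\medskip
(3) We use Hatcher's example; see \cite[Section 6.4]{Igu02} and \cite{BHSW10}. For each $j\geq1$ there is $l$ such that, for all large $N$, there is a smoothly nontrivial $D^N$-bundle over $S^{4j}$ which is obtained from $S^{4j}\times D^N$ by attaching fiberwise an $(l-1)$-handle and an $l$-handle.

In each fiber, consider the embeddings into $\R^N$ which are standard on a fixed small ball in the original $D^N$. They form a weakly contractible space, because the space of embeddings of any $N$-disk into $\R^N$ is equivalent to $GL(N)$ through the derivative at a point. Hence the bundle can be embedded fiberwise in $\R^N$. If $n>l$, the embedded fibers with their Morse functions give a map $S^{4j}\to\cF_n$. Its projection to $\cD$ is not null-homotopic, since the bundle is nontrivial. By Theorem \ref{main} this projection is homotopic to a map into $\cS_n$. Thus $\pi_{4j}(\cS_n)\neq0$.
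\end{proof}

\begin{proof}[Proof of Theorem \ref{three convex}]
By Theorem \ref{main} we can work with $\pi_0(\cF_3)$.

\medskip
\noindent\textbf{Step 1:} The invariant.

A Morse function of index less than $3$ gives a handle decomposition of $\Omega$, whose cores form a finite $2$-complex. Collapsing a maximal tree yields a presentation of $\pi_1(\Omega)$. Along a generic path in $\cF_3$, the complex changes by homotopies of the attaching maps and by elementary expansions and collapses of dimension at most $2$. Neither these changes nor the choice of the tree affect the stable Andrews--Curtis class \cite[Chapter I]{HAM93}. So the class depends only on the component in $\cF_3$.

\medskip
\noindent\textbf{Step 2:} For $N\geq6$, each finite presentation is realized by an embedded handlebody with one $0$-handle, and this handlebody is unique up to isotopy.

We argue by general position, as in \cite{AC65}. Let $V\subset\R^N$ be a ball with one $1$-handle for each generator. It is unique up to isotopy. The inclusion $\partial V\subset V$ is an isomorphism on $\pi_1$, and the complement of $V$ is $2$-connected. The relators are represented by disjoint embedded circles in $\partial V$, which are unique up to isotopy because $\dim\partial V\geq4$. These circles bound disjoint embedded disks in the complement of $V$. The disks are unique up to homotopy relative to their boundaries. They are therefore unique up to isotopy, because $2+2+1<N$. Thickening the disks gives the handlebody, and the thickening is unique by the uniqueness of tubular neighborhoods.

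\medskip
\noindent\textbf{Step 3:} Conclusion.

Let $n\geq5$. Step 2 shows that the invariant is surjective. By cancelling the extra $0$-handles, we see that every component of $\cF_3$ contains one of the handlebodies of Step 2. Each elementary operation on presentations is induced by handle slides, by the birth of a pair of indices $1$ and $2$, or by changing the labels, orientations or base paths of the handles. By the uniqueness in Step 2, equivalent presentations give the same component. So the invariant is bijective.

If $\partial\Omega$ is a sphere, then $\Omega$ is contractible, so the presentation is balanced and presents the trivial group. Conversely, for such a presentation $\Omega$ is contractible. Its boundary is simply connected because all indices are at most $N-3$. Thus $\Omega$ is a disk by the h-cobordism theorem. Hence $\pi_0(\cS_3)$ is the set of classes of balanced presentations of the trivial group, which proves (1).

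For (2), Gompf \cite{Gom91} showed that $D^4$ has a handle decomposition with one $0$-handle, two $1$-handles and two $2$-handles which realizes the given presentation. This is a point of $\cF_3$ whose domain is the round ball in $\R^4$. By Theorem \ref{main} it is joined in $\cF_3$ to a point of $\cP_3$, whose boundary is the required sphere.
\end{proof}

It remains to relate the flow to $\cF_k$. For nondegenerate singularities, the correspondence with handles is due to Sun--Wang--Xue \cite{SWX25}. The next lemma allows arbitrary degenerate ones.

\begin{Lemma}\label{arrival}
Suppose that the flow of $\Omega\in\cC_n$ only has singularities modeled on $S^{n-j}\times\R^j$ with $j<k$. Then there is a function $\tilde\vp$ with $(\Omega,\tilde\vp)\in\cP_n\cap\cF_k$.
\end{Lemma}

\begin{proof}
We use the following facts from \cite{Whi00,Whi03,Whi15,HK17a}. The set $Z\subset\Omega$ of singular points is compact and has Hausdorff dimension at most $n-1$. Along any sequence of regular points approaching $Z$ we have $H\to\infty$. After rescaling so that $H=1$ at these points, a subsequence of the flows converges smoothly, up to the time of the base point, to a convex noncollapsed ancient flow. The blow-down of this limit is a sphere or a cylinder.

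Let $-\vp(z)$ be the time at which the flow passes through $z$. On $\Omega\setminus Z$ the function $\vp$ is smooth, $|\nabla\vp|=1/H$, and the level sets are mean convex. The form $\Hess\vp$ is invariant under parabolic rescaling, so it is bounded on $\Omega\setminus Z$. Consequently $\vp\in C^{1,1}$.

\medskip
\noindent\textbf{Claim:} There are $c>0$ and a neighborhood $U$ of $Z$ such that $\tr_P\Hess\vp\geq c$ on $U\setminus Z$ for all $k$-planes $P$.

Let regular points $z_i$ converge to $z\in Z$, and pass to a rescaled limit flow as above. Then $\Hess\vp(z_i)$ converges to the corresponding form $B$ of the limit, and it is enough to show that $B$ is $k$-positive. Convex ancient flows have concave arrival time \cite[Section 3]{BLL23}, so $B\geq0$. It remains to see that the nullity of $B$ is less than $k$.

Let $S^{n-j'}\times\R^{j'}$ be the blow-down of the limit. By Huisken's monotonicity formula, its Gaussian density is at most the density at $z$. The densities of the cylinders increase strictly with the number of flat directions, so $j'<k$.

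The restriction of $B$ to the tangent hyperplane is the second fundamental form. Let $l$ be the nullity of this restriction. By the strong maximum principle the limit splits off $\R^l$, so $l\leq j'$. If $l<j'$, the nullity of $B$ is at most $l+1\leq j'$. If $l=j'$, the cross section has a spherical blow-down. It is then compact and shrinks to a round point, so the monotonicity formula forces it to be a shrinking sphere. In this case the limit is the cylinder itself, and $B$ has nullity $j'$. This proves the claim.

\medskip
Let $\vp_\ve$ be a mollification of $\vp$, and let $\theta$ be a cutoff function, compactly supported in $U\cap\operatorname{int}\Omega$, with $\theta=1$ near $Z$. Put $\tilde\vp=\vp+\theta(\vp_\ve-\vp)$. Near $Z$, the Hessian of $\tilde\vp$ is an average of forms satisfying the claim. So it is $k$-positive, and hence $n$-positive. Away from $Z$ we have $\tilde\vp\to\vp$ in $C^2$ as $\ve\to0$, so $\tilde\vp$ is $n$-convex and has no critical points there when $\ve$ is small.
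\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
The level set flow of a $k$-convex hypersurface only has singularities with $j<k$ \cite{CHN13,HK17a}. Thus (b) implies (a).

Assume (a). Lemma \ref{arrival} gives a point of $\cP_n\cap\cF_k$ whose domain lies in the component of $M$ in $\cC_n$. By Theorem \ref{main} it is joined in $\cF_k$ to a point of $\cP_k$. This is a path in $\cF_n$ with both ends in $\cP_n$. Applying Theorem \ref{main} again, now with $n$ in place of $k$, we see that the two domains are joined in $\cC_n$. This is (b).

If (b) holds, a Morse function as in Lemma \ref{projection} gives a handle decomposition of $\Omega$ with indices less than $k$. Conversely, given such a decomposition, Theorem \ref{main} yields a $k$-convex hypersurface isotopic to $M$. For $n\geq5$ the isotopy can be chosen mean convex by Theorem \ref{mean convex}(1). The statement about spheres in $\R^4$ follows from the case $k=2$ and Theorem \ref{two convex}.
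\end{proof}

\begin{appendix}

\section{The profile function}\label{app:profile}

We prove Lemma \ref{profile}. Let $\xi\geq0$ be a smooth function with $\xi=1$ on $[0,\delta/4]$ and $\xi=0$ on $[\delta/2,\infty)$. Choose $a>0$ so small that $ar^{-\delta}|\xi'|\leq\delta$, and put $v=ar^{-\delta}\xi$. Then
\[
v'\geq-\delta\Big(1+\frac vr\Big),
\]
and $v\geq2$ on some interval $(0,2r_1]$.

Let $\Theta$ be a smooth, concave, nondecreasing function on $[0,\infty)$ with $\Theta(0)=0$, $\Theta'\leq1$, and $\Theta=1$ on $[2,\infty)$. Since $v\Theta'(v)\leq\Theta(v)$, the function $\Theta(v)$ satisfies the same differential inequality as $v$. It equals $1$ on $(0,2r_1]$. Multiply it by a nondecreasing smooth function which vanishes near $0$ and equals $1$ on $[r_1,\infty)$. The result $\sigma_1$ takes values in $[0,1]$, has compact support in $(0,\delta)$, equals $1$ on $[r_1,2r_1]$, and satisfies the inequality in \eqref{profile ineq}.

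The function $\sigma=t\sigma_1$ satisfies this inequality for every $0<t<1$. Define
\[
G(r)=-\int_r^\infty\frac{\sigma(s)}{\sqrt{1-\sigma(s)^2}}\,ds .
\]
Then $G(0)\leq-r_1t/\sqrt{1-t^2}$, which is less than $-D$ for $t$ close to $1$.

\section{Families with finitely many critical points}\label{app:finite}

Let $W\subset\R^N$ be a compact domain, and let $\vp_b$, $b\in D^m$, be a continuous family of defining functions. By the Weierstrass theorem and a partition of unity in $b$, there is a continuous family of polynomials, of degree less than some $d\geq2$, which is as close to $\vp_b$ in $C^2(W)$ as we wish. Add $\ve\sum_iz_i^d$ with a very small $\ve>0$, and call the result $p_b$.

The leading terms of the equations $\partial_ip_b=0$ are $\ve d\,z_i^{d-1}$. So the complex projective variety defined by the homogenized equations misses the hyperplane at infinity, and is therefore finite. Hence every $p_b$ has finitely many critical points.

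Choose a closed collar of $\partial W$ in which no $\vp_b$ has a critical point. Let $\theta$ be a cutoff function which vanishes near $\partial W$ and equals $1$ outside the collar. If the approximation is close enough, $\vp_b+\theta(p_b-\vp_b)$ is a defining function with finitely many critical points. Having index less than $k$ and being $k$-convex are both $C^2$ open conditions. So the linear homotopy from $\vp_b$ to this function preserves the first condition over $D^m$ and the second over $\partial D^m$, as required in the proof of Theorem \ref{main}.

\end{appendix}

\end{document}
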